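\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}\newcommand{\HH}{\mathbb H}
\newcommand{\im}{\operatorname{Im}}\newcommand{\osc}{\operatorname{osc}}

\begin{document}

\title[Deift's problem for the KP-II equation]{Deift's Problem for the KP-II Equation: Slit Domains, Electrostatics and Monotonicity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We solve the analogue of Deift's problem for the Kadomtsev--Petviashvili II equation on the plane, for small quasi-periodic initial data. For any number of frequencies, and under a Diophantine condition in the $x$-direction only, the solution exists for all time, stays small, and is almost periodic in time. The data need only finitely many derivatives. The Korteweg--de Vries equation is a special case, for which Damanik--Goldstein and Binder--Damanik--Goldstein--Lukic proved the result with analytic data.

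The proof uses no KAM iteration. We describe finite-gap solutions by systems of horizontal slits, estimate their theta functions uniformly in the genus by potential theory, and match the initial data by a degree argument.
\end{abstract}

\maketitle

\section{Introduction}
This paper concerns the Cauchy problem for the KP-II equation
\begin{equation}\label{kp}
\partial_x\big(4u_t-6uu_x-u_{xxx}\big)=3u_{yy},\qquad (x,y)\in\R^2,
\end{equation}
with quasi-periodic initial data
\begin{equation}\label{data}
u(0,x,y)=U_0(x\omega+y\omega').
\end{equation}
Here $U_0$ is a real function on $\T^\nu=(\R/2\pi\Z)^\nu$ and $\omega,\omega'\in\R^\nu$. Equation \eqref{kp} models weakly two-dimensional waves in shallow water, and \eqref{data} is a superposition of wave trains with incommensurate wave vectors. When $\omega'=0$, the problem becomes the one for the KdV equation
\begin{equation}\label{kdv}
4u_t=6uu_x+u_{xxx}.
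\end{equation}

\subsection{Deift's problem}
\subsubsection{The KdV equation}
McKean and Trubowitz \cite{MT} proved that spatially periodic solutions of \eqref{kdv} are almost periodic in time. Deift \cite{De1,De2} asked whether this remains true for almost periodic data. Even global existence is a serious part of the question, because the polynomial conservation laws control only spatial averages.

Egorova \cite{Eg} treated a class of limit-periodic data, and Tsugawa \cite{Ts} obtained local solutions for quasi-periodic data. Recall that $\omega$ is \emph{Diophantine} if, for some $\kappa_0,\sigma_0>0$,
\[
|m\cdot\omega|\ge\kappa_0|m|^{-\sigma_0}\qquad\text{for all }m\in\Z^\nu\setminus\{0\},
\]
where $|m|$ is the $\ell^1$ norm. For small analytic data with Diophantine frequency, Damanik and Goldstein \cite{DG2} proved global existence, using their multiscale comparison of spectral gaps with Fourier coefficients \cite{DG1}. Binder, Damanik, Goldstein and Lukic \cite{BDGL} then proved almost periodicity in time; see \cite{EVY} for a wider class of reflectionless data. Some hypothesis is necessary: Chapouto, Killip and Vi\c{s}an \cite{CKV} found almost periodic data whose evolution loses almost periodicity in space.

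\subsubsection{The KP-II equation}
For doubly periodic data, Bourgain \cite{Bo} proved that \eqref{kp} is globally well posed. Krichever \cite{Kr2} showed that finite-gap potentials are dense among smooth periodic ones, and Feldman, Kn\"orrer and Trubowitz \cite{FKT} proved almost periodicity in time. The finite-gap solutions of \cite{Kr1} are quasi-periodic, but they form finite-dimensional families. For general data of the form \eqref{data} we know of no earlier global existence theorem, however small and regular $U_0$ may be. Our main result gives both existence and almost periodicity.

\begin{theorem}\label{main}
Let $\omega\in\R^\nu$ be Diophantine, let $\omega'\in\R^\nu$ be arbitrary, and let $L\ge4$ be an integer. There are $L'\in\mathbb N$ and $\varepsilon,C>0$ with the following property. Suppose that $U_0$ is real, has mean zero, and satisfies $\|U_0\|_{C^{L'}}\le\varepsilon$. Then there is a unique real $U\in C^1(\R,C^L(\T^\nu))$, of mean zero at each time, such that $u(t,x,y)=U(t,x\omega+y\omega')$ solves \eqref{kp}--\eqref{data}. Moreover:
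\begin{enumerate}
\item $\sup_{t\in\R}\|U(t)\|_{C^L}\le C\|U_0\|_{C^{L'}}^{1/4}$;
\item the map $t\mapsto U(t)\in C^L(\T^\nu)$ is almost periodic in the sense of Bohr.
\end{enumerate}
\end{theorem}

\begin{remark}
\begin{enumerate}
\item No condition is placed on $\omega'$ or on the time frequencies, and no small data are excluded.
\item The mean can be arbitrary, since $c+u(t,x+\frac32ct,y)$ solves \eqref{kp} whenever $u$ does.
\item We do not treat large data or Liouville $\omega$, and we do not optimize $L'$.
\end{enumerate}
\end{remark}

\subsection{Application: KdV with finitely differentiable data}
If $\omega'=0$, then $4u_t-6uu_x-u_{xxx}$ is independent of $x$ and has mean zero, so it vanishes. This removes the analyticity assumption of \cite{DG2,BDGL}.

\begin{corollary}
Let $\omega$ be Diophantine. There are $L'$ and $\varepsilon>0$ such that, for every real $U_0$ with $\|U_0\|_{C^{L'}}\le\varepsilon$, equation \eqref{kdv} has a bounded global solution with initial value $U_0(x\omega)$ that is quasi-periodic in $x$ and almost periodic in $t$.
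\end{corollary}

\subsection{Difficulties and methods}
Three obstacles separate \eqref{kp} from \eqref{kdv}.
\begin{enumerate}
\item The Lax operator $\partial_y-\partial_x^2-u$ is not self-adjoint and has no finite-dimensional transfer matrices.
\item Spectral gaps become holes in a half-plane. The resonant points at which they open may be dense, so small holes cluster around large ones.
\item Near such clusters, the map from spectral data to Fourier coefficients is not a small perturbation of its linear part.
\end{enumerate}

\subsubsection{Electrostatics}
In the quasi-momentum coordinate, the holes are horizontal slits at the heights $m\cdot\omega/2$. This picture goes back to Marchenko--Ostrovskii \cite{MO} for Hill's operator and to Krichever \cite{Kr2} for the heat operator. The Diophantine condition separates the heights, whatever the lengths of the slits. The exponent in the theta series is the energy of integer charges placed on the slits, and we bound it from below independently of the genus.

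\subsubsection{Monotonicity}
The imaginary part of the quasi-energy increases along horizontal lines. A Harnack argument makes this quantitative. It gives a lower bound for the one small divisor that is not controlled directly by $\omega$.

\subsection{Ideas of the proof}
As in \cite{DGL}, we approximate the frequencies by periodic ones. We then look for a finite-gap potential with prescribed Fourier coefficients up to a large order $N$.

The main step is an a priori bound in the spirit of \cite{DG1}: if the gaps obey a power bound and the Fourier coefficients obey its square, then the gaps obey the bound strictly. To prove it, we evaluate the Bloch function at a point close to one slit, where the contribution of that slit is amplified. A commutator identity compares this contribution with the Fourier coefficients of $u$. Brouwer's degree then produces the finite-gap potential. Its evolution only rotates the phases in the theta series, so all bounds are uniform in time and pass to the limit.

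\subsection{Outline of the paper}
Section \ref{pre} collects the classical tools and fixes the notation. Section \ref{elec} contains the electrostatic estimates, and Section \ref{mono} the monotonicity estimate. The a priori bound is proved in Section \ref{apr}, and the degree argument is in Section \ref{deg}. Section \ref{fin} completes the proof of Theorem \ref{main}.

\section{Preliminaries}\label{pre}

\subsection{Slit domains}
In the upper half-plane $\HH$, consider finitely many horizontal slits at distinct heights,
\[
I_j=[p_j-l_j,\,p_j+l_j],\qquad p_j=c_j+ih_j,\qquad l_j,h_j>0,
\]
and put $D=\HH\setminus\bigcup I_j$. Let $\mathcal V$ be the space of real functions on $\HH$ with finite Dirichlet integral that vanish on $\R$ and are constant on each slit. Its inner product is $(f,g)=\frac1{2\pi}\int\nabla f\cdot\nabla g$. Define $G_j\in\mathcal V$ and the matrix $b$ by
\[
(G_j,f)=f(I_j)\quad(f\in\mathcal V),\qquad b_{ij}=(G_i,G_j)=G_j(I_i).
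\]
The function $G_j$ is continuous on $\overline\HH\cup\{\infty\}$ and harmonic in $D$. Its flux is $2\pi$ at $I_j$ and zero at the other slits.

Since $G_j$ is the unique minimizer of $(f,f)-2f(I_j)$, truncation gives $0\le G_j\le b_{jj}$. For $0<t<b_{jj}$, the subsets $\{G_j>t\}$ and $\{G_j<t\}$ of $\overline\HH$ are connected. Indeed, on a component that meets neither $I_j$ nor $\R$ we could replace $G_j$ by $t$. In particular, $G_j$ obeys the maximum and minimum principles in any disc in $\HH\setminus I_j$. Pairing the truncations with $G_j$ gives
\begin{equation}\label{trunc}
\|\min(G_j,t)\|_{\mathcal V}^2=t,\qquad\|(G_j-t)_+\|_{\mathcal V}^2=b_{jj}-t.
\end{equation}

\begin{lemma}\label{range}
Let $v$ be continuous on $\overline\HH\cup\{\infty\}$, zero on $\R$, and harmonic in $D$ with zero flux at every slit. Then $\sup|v|\le\sum_j\osc_{I_j}v$.
\end{lemma}
\begin{proof}
Suppose that a regular value $t>0$ is attained, but not on any slit. Then the compact set $\{v\ge t\}$ is bounded by closed curves in $D$ with nonzero total flux, which is impossible. The same holds for $t<0$. So the intervals $v(I_j)$ cover the range of $v$ up to a null set.
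\end{proof}

\subsection{Two extremal rings}
Give the annulus $1<|q|<R$ the modulus $\log R$. A function equal to $0$ and $1$ on the two complementary components of a ring of modulus $\mathfrak m$ satisfies $(f,f)\ge1/\mathfrak m$. Put $\chi(q,q')=|q-q'|/|q-\overline{q'}|$. We use two classical facts \cite[Ch.~III]{Ah}.
\begin{itemize}
\item (Gr\"otzsch) A ring in $\HH$ that separates $q,q'$ from $\R$ has modulus at most $\mathfrak g(\chi(q,q'))$. Here $\mathfrak g(\chi)\le\log(4/\chi)$, and $\mathfrak g(\chi)\to0$ as $\chi\to1$.
\item (Teichm\"uller) A ring that separates $-1,0$ from $w,\infty$ has modulus at most $\log(16(|w|+1))$.
\end{itemize}

\begin{lemma}\label{rings}
For $q\in\HH$, $q'\in I_j$ and $r>l_j$,
\[
G_j(q)\le\mathfrak g(\chi(q,q')),\qquad b_{jj}-G_j(p_j+r)\le\log(16r/l_j).
\]
\end{lemma}
\begin{proof}
If $0<t<G_j(q)$, the set $\{G_j>t\}$ contains an arc from $q$ to $q'$. Apply Gr\"otzsch's bound and \eqref{trunc} to $\min(G_j,t)/t$. If $G_j(p_j+r)<t<b_{jj}$, the set $\{G_j<t\}$ contains a curve from $p_j+r$ to $\infty$. Apply Teichm\"uller's bound to $(G_j-t)_+/(b_{jj}-t)$, extended by zero to $\C$.
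\end{proof}

\subsection{Finite-gap solutions}
Let $E$ and $F$ be the holomorphic functions on $D$ that are real on $\R$, have constant imaginary part on each slit, and satisfy $E=p^2+O(1/p)$ and $F=p^3+O(1/p)$ at infinity. They are obtained by solving a Dirichlet problem and removing the fluxes with the $G_j$. Put $H=\im E$. Let $A_j$ be the holomorphic function on $D$, defined modulo $2\pi$, with $\im A_j=G_j$ and $A_j(\infty)=0$. If there are $g$ slits, set
\[
\theta(Z)=\sum_{n\in\Z^g}e^{-\langle bn,n\rangle+i\langle n,Z\rangle}.
\]
In all our applications $\theta$ is positive on $\R^g$.

The Schottky double of $D$ is a compact Riemann surface of genus $g$. Take the boundary circles over the slits as $a$-cycles, and take $1/p$ as local parameter at $\infty$. By reflection, $i\,dA_j$ extend to the normalized holomorphic differentials, and $dp,dE,dF$ extend to normalized differentials of the second kind. The $b$-periods of $d\Omega$, for $\Omega=A_i,p,E,F$, are $2i\im\Omega(I_j)$. In this notation the standard formulas read as follows.

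\begin{theorem}[{Krichever \cite{Kr1}; see \cite[Ch.~3]{BBEIM}}]\label{krich}
For $\zeta\in\R^g$ put
\[
Z_j=\zeta_j+2h_jx+2H(I_j)y+2\im F(I_j)\,t.
\]
Then $u=2\partial_x^2\log\theta(Z)$ solves \eqref{kp}. For each $p\in D$ and each $t$, the function $\psi=e^{px+E(p)y}\theta(Z+A(p))/\theta(Z)$ solves $\psi_y=\psi_{xx}+u\psi$.
\end{theorem}

There is no additive constant in $u$, because the local parameter is exactly $1/p$. Since $\theta$ is even, $\psi^*=e^{-px-Ey}\theta(Z-A)/\theta(Z)$ solves $-\psi^*_y=\psi^*_{xx}+u\psi^*$. We also need Fay's identity, with one of its two points at $\infty$.

\begin{theorem}[{\cite[Cor.~2.12]{Fay}}]\label{fay}
For $p\in D$ there is a number $K(p)$, independent of $Z$, such that
\[
\frac{\theta(Z+A(p))\,\theta(Z-A(p))}{\theta(Z)^2}=K(p)\Big(1+\sum_{i,j}2h_iA_j'(p)\,\partial_i\partial_j\log\theta(Z)\Big).
\]
\end{theorem}

\subsection{Frequency lattices and weights}
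Fix $\nu$, $\sigma>0$ and $0<\kappa\le1$. Let $\Lambda\subset\R^2$ be a \emph{discrete} subgroup with $\nu$ chosen generators, and let $|k|$ be the word norm. Write $k=(\xi_k,\eta_k)$, and assume
\begin{equation}\label{dc}
|\xi_k|\ge\kappa|k|^{-\sigma},\qquad|\xi_k|+|\eta_k|\le\kappa^{-1}|k|\qquad(k\ne0).
\end{equation}
Put $e_k=e^{i(\xi_kx+\eta_ky)}$. For $f=\sum_{k\in\Lambda}\hat f(k)e_k$, write $\langle f\rangle=\hat f(0)$ and $\|f\|_W=\sum|\hat f(k)|$. Let
\[
J=\{k\in\Lambda:\ \xi_k>0,\ |k|\le N\}.
\]
Given a large integer $s$ and a real number $M\ge s$, define $\lambda_0=0$ and
\[
\lambda_k=s\log(M|k|),\qquad\rho_k=e^{-\lambda_k}\qquad(k\ne0).
\]
For $n\in\Z^J$ put $\|n\|=\sum_j|n_j|\lambda_j$ and $[n]=\sum_jn_jj\in\Lambda$. The weight $\lambda$ is subadditive, so $\lambda_{[n]}\le\|n\|$.

\smallskip
\noindent\textbf{Convention.} The symbol $o(1)$ denotes a quantity that tends to zero as $s\to\infty$, at a rate depending only on $\nu,\kappa,\sigma$. It is uniform in $\Lambda$, $M$, $N$, the slits and all indices. We write $o(X)=o(1)X$, and we always take $s$ large.
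\smallskip

Thus $C|k|^C\le e^{o(\lambda_k)}$ for fixed $C$, and $\lambda_m\ge(1-o(1))\lambda_k$ when $|m|\ge|k|/8>0$. A ball of radius $R\ge1$ in $\Lambda$ has at most $(3R)^\nu$ elements, so
\begin{equation}\label{sum}
\sum_{k\ne0}e^{-\lambda_k/\sqrt s}=o(1),\qquad\sum_{n\ne0}e^{-\|n\|/\sqrt s}=o(1).
\end{equation}
Consequently, the sum of $e^{-(1-o(1))\|n\|}$ over $\|n\|\ge X>0$ is at most $e^{-(1-o(1))X}$. We use this without further comment.

\section{Electrostatic estimates}\label{elec}

\subsection{Admissible configurations}
A \emph{configuration} is a point $(z,c)\in\C^J\times\R^J$. It determines slits and phases by
\[
h_j=\xi_j/2,\qquad p_j=c_j+ih_j,\qquad z_j=l_je^{i\zeta_j}.
\]
Slits with $z_j=0$ are omitted, and the corresponding $n_j$ are zero in all sums. Put $a_j=e^{-b_{jj}}$, with $a_j=0$ for an omitted slit.

\begin{definition}
A configuration is \emph{admissible} if $a_j\le\rho_j$ and $|4h_jc_j-\eta_j|\le2$ for all $j\in J$.
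\end{definition}

All configurations in Sections \ref{elec}--\ref{apr} are admissible. Lemma \ref{rings}, applied to the two ends of $I_j$, gives $l_j/\sqrt{l_j^2+h_j^2}\le4a_j$. Hence
\begin{equation}\label{length}
l_j\le5h_ja_j\le\rho_j^{1-o(1)},
\end{equation}
and Lemma \ref{range} gives
\begin{equation}\label{Hb}
\sup|H-\im p^2|\le\sum_j4h_jl_j\le\tfrac12.
\end{equation}
Put $d_j=\frac\kappa2(2|j|)^{-\sigma}$. By \eqref{dc},
\begin{equation}\label{sep}
h_j\ge d_j,\qquad|h_i-h_j|\ge d_j\quad\text{if }i\ne j\text{ and }|i|\le|j|.
\end{equation}
Let $R_j=\epsilon_jd_j$, where $\epsilon_j=c_\nu|j|^{-\nu-1}$ and $c_\nu$ is so small that $\sum\epsilon_j\le1/10$. Then $\log(1/R_j)=o(\lambda_j)$ and $l_j<R_j$.

\subsection{The energy of integer charges}
\begin{proposition}\label{energy}
For every integer vector $n$,
\[
\langle bn,n\rangle\ge\sum_j|n_j|\log\frac{R_j^3}{e\,l_j}\ge(1-o(1))\|n\|.
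\]
In particular, $a_j\le l_j\rho_j^{-o(1)}$.
\end{proposition}
\begin{proof}
Order the slits so that $|j|$ is nondecreasing, and let $B_j$ be the closed disc of radius $R_j$ about $p_j$. Let $\mathcal R_j$ be the set of $t\in(l_j,R_j)$ for which the circle $|q-p_j|=t$ misses every $B_i$ with $i>j$. By \eqref{sep}, the disc $B_i$ excludes radii of logarithmic measure at most $3\epsilon_i$. So
\[
\beta_j:=\int_{\mathcal R_j}\frac{dt}t\ge\log\frac{R_j}{l_j}-1.
\]
Define $f_j(q)=\int_{\mathcal R_j\cap(|q-p_j|,\infty)}dt/t$. This function is supported in $B_j$, equals $\beta_j$ on $I_j$, vanishes on $I_i$ for $i<j$, and is constant on $B_i$ for $i>j$. Therefore $f_j\in\mathcal V$ and $(f_i,f_j)=\delta_{ij}\beta_j$.

Fix $i$. Let $j_1<\dots<j_m$ be the indices $j<i$ with $p_i\in B_j$, and put $j_{m+1}=i$. By \eqref{sep},
\[
|h_i-h_{j_a}|\ge d_{j_{a+1}}-R_{j_{a+1}}\ge R_{j_{a+1}}.
\]
Hence $f_{j_a}(I_i)\le\log(R_{j_a}/R_{j_{a+1}})$. These bounds telescope to $\sum_{j<i}f_j(I_i)\le\log(1/R_i)$.

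Now take $f=\sum\operatorname{sgn}(n_j)f_j$ and expand $\|\sum n_jG_j-f\|_{\mathcal V}^2\ge0$. We obtain
\[
\langle bn,n\rangle\ge2\sum_in_if(I_i)-(f,f)\ge\sum_i|n_i|\big(\beta_i-2\log(1/R_i)\big).
\]
This is the first inequality. The second follows from \eqref{length}.
\end{proof}

With a configuration we associate the real periodic functions
\begin{equation}\label{tau}
\tau=\sum_n\gamma_ne_{[n]},\qquad\gamma_n=e^{-\langle bn,n\rangle+i\langle n,\zeta\rangle},\qquad u=2\partial_x^2\log\tau.
\end{equation}
By Proposition \ref{energy}, $\tau-1$ has norm at most $1/2$ in a Wiener algebra with weight $e^{(1-o(1))\lambda_m}$. Hence
\begin{equation}\label{wiener}
\sum_m|\hat f(m)|\,e^{(1-o(1))\lambda_m}\le2\qquad\text{for }f=\tau^{-1},\ \log\tau,\ u.
\end{equation}

\subsection{The potentials near one slit}
Fix $k\in J$ with $z_k\ne0$. In this subsection, in Section \ref{mono} and in Section \ref{interior}, we write
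\begin{equation}\label{point}
\rho=\rho_k,\qquad r=\rho^{1/20},\qquad p_*=p_k+r.
\end{equation}
Then $l_k\le r/100$ and $r\le R_k$. The point $p_*$ lies in $D$, since $I_k$ is the only slit at its height.

\begin{lemma}\label{near}
We have $G_k(p_*)\le\log(1/r)+o(\lambda_k)$ and $|\nabla G_k(p_*)|\le\rho^{-o(1)}/r$. For $j\ne k$,
\begin{gather*}
|\nabla G_j(p_*)|\le e^{o(\lambda_j+\lambda_k)},\\
|G_j(p_*)-b_{jk}|\le\min\big\{re^{o(\lambda_j+\lambda_k)},\ o(\lambda_j)\big\}.
\end{gather*}
\end{lemma}
\begin{proof}
Let $j\ne k$ and $R=\min(R_j,R_k)$. By \eqref{sep} and Lemma \ref{rings}, $G_j\le o(\lambda_j+\lambda_k)$ on $B(p_*,R)$, and likewise at $p_k$. Put $\mathcal E(t)=\int_{B(p_*,t)}|\nabla G_j|^2$. By \eqref{trunc}, $\mathcal E(R)\le o(\lambda_j+\lambda_k)$.

The disc $B(p_*,R)$ can meet only $I_k$ and slits with $|i|>|k|$. The radii $t<R$ whose circles meet a slit have logarithmic measure at most $3l_k/r+\sum2l_i/d_i\le1$. For any other radius, the enclosed slits carry no flux. Green's formula and Wirtinger's inequality then give
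\[
\mathcal E(t)=\int_{\partial B(p_*,t)}(G_j-\bar G)\,\partial_nG_j\le\frac t2\,\mathcal E'(t),
\]
where $\bar G$ is the mean over the circle. Hence $\mathcal E(t)\le e^2(t/R)^2\mathcal E(R)$. Letting $t\to0$ proves the gradient bound.

If $4r\le R$, then on some circle of radius between $2r$ and $4r$ the oscillation of $G_j$ is at most $C\mathcal E(4r)^{1/2}$. The maximum and minimum principles give $|G_j(p_*)-b_{jk}|\le re^{o(\lambda_j+\lambda_k)}$. If $4r>R$, the same inequality follows from the upper bound on $G_j$. The bound $o(\lambda_j)$ follows from this inequality when $|j|\le|k|$, and from the upper bound on $G_j$ when $|j|>|k|$.

For $j=k$, take $R=r/2$. Lemma \ref{rings} gives $G_k\le\log(1/r)+o(\lambda_k)$ on $B(p_*,R)$, and the gradient is estimated as before.
\end{proof}

\section{Monotonicity of the quasi-energy}\label{mono}

The first lemma is the classical count of zeros on a real curve; compare \cite{Kr2}.

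\begin{lemma}\label{pos}
For any system of slits, $\im E'>0$ in $D$.
\end{lemma}
\begin{proof}
Let $\alpha\in\R$. On the double, $dE-\alpha\,dp$ has a single pole, of order three, so it has $2g+1$ zeros. The function $E-\alpha p$ has constant imaginary part on each boundary component. Its real part has at least two critical points on the circle over each slit, and at least one on $\R$. These account for all the zeros. So $E'$ takes no real value in $D$, and the sign of $\im E'$ is determined at infinity.
\end{proof}

\begin{proposition}\label{divisor}
With the notation \eqref{point}, $H(p_*)-H(p_k)\ge r^4/2$.
\end{proposition}
\begin{proof}
For $0<t\le1$, keep only the slits with $\rho_j\ge t^{12}$. Denote the resulting objects by $D_t,E_t,H_t$. The bound \eqref{Hb} also holds for $H_t$, and a deleted slit $I_j$ is at distance at least $d_j$ from $\partial D_t$. So $\im E_t'\le2h_j+1/d_j$ on $I_j$. By Lemma \ref{range} and \eqref{length},
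\begin{equation}\label{Ht}
\sup|H-H_t|\le\sum_{\rho_j<t^{12}}\rho_j^{1-o(1)}\le t^{11}.
\end{equation}
We claim that
\begin{equation}\label{claim}
\im E_t'(q)\ge t^3\qquad\text{if }q\in D_t\text{ and }\operatorname{dist}(q,\partial D_t)\ge t.
\end{equation}
If no slit is kept, then $\im E'_t(q)=2\im q$ and the claim is clear. Repeated square roots of $t$ reach this case. It therefore suffices to deduce \eqref{claim} from the claim for $\sqrt t$, assuming that some slit is kept.

In that case $t^{12}\le s^{-s}$. The heights of the components of $\partial D_t$ differ by at least $t^{o(1)}\ge10\sqrt t$, so $B(q,4\sqrt t)$ meets at most one of them. Move vertically from $q$, away from the height of that component, or upward if there is none. After a displacement $v\le\sqrt t$, the distance to $\partial D_t$ is at least $\sqrt{t^2+v^2}$. Let $q'$ be the point reached at $v=\sqrt t$. The claim for $\sqrt t$, the bound \eqref{Ht} and the interior gradient estimate give
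\[
\im E_t'(q')\ge t^{3/2}-4t^5\ge\tfrac12t^{3/2}.
\]
By Lemma \ref{pos}, $\im E'_t$ is a positive harmonic function. Harnack's inequality yields
\[
\im E'_t(q)\ge\im E'_t(q')\exp\Big(-\int_0^{\sqrt t}\frac{2\,dv}{\sqrt{t^2+v^2}}\Big)\ge\frac{t^{5/2}}{18}\ge t^3.
\]
This proves \eqref{claim}.

Now take $t=r$. The slits kept have $|j|<|k|$, so the segment $[p_k,p_*]$ is at distance at least $d_k\ge r$ from $\partial D_r$. Thus $H(p_*)-H(p_k)\ge r^4-2r^{11}\ge r^4/2$.
\end{proof}

\section{An a priori bound for the gaps}\label{apr}

\begin{proposition}\label{apriori}
Let $s$ be large in terms of $\nu,\kappa,\sigma$. There is $N_0=N_0(\Lambda,s)$ such that the following holds for $N\ge N_0$ and $M\ge s$. If an admissible configuration satisfies
\begin{equation}\label{hyp}
2H(p_j)=\eta_j,\qquad|\hat u(j)|\le\rho_j^2\qquad(j\in J),
\end{equation}
then $a_k<\rho_k$ for every $k\in J$.
\end{proposition}

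We treat $|k|\le N/2$ and $|k|>N/2$ separately. We may assume $z_k\ne0$.

\subsection{Modes away from the truncation}\label{interior}
Let $|k|\le N/2$. By the first equation in \eqref{hyp}, $\tau$ is the function $\theta(Z)$ of Theorem \ref{krich} at $t=0$. Put
\[
\varphi=\theta(Z+A(p_*))/\tau,\qquad\varphi^*=\theta(Z-A(p_*))/\tau.
\]
Call $m\in\Lambda$ \emph{large} if $|m|\ge|k|/4$, and let $\|f\|_{\rm lg}$ be the sum of $|\hat f(m)|$ over large $m$. Let $\Pi$ be the Fourier projection onto $\{m:|m+k|\le|k|/2\}$.

\begin{lemma}\label{bloch}
Let $\mu=e^{-b_{kk}-i\zeta_k-iA_k(p_*)}$. Then:
\begin{enumerate}
\item $\|f\|_W\le\rho^{-o(1)}$ and $\|f\|_{\rm lg}\le\rho^{1-o(1)}/r$ for $f=\varphi,\varphi^*,u$;
\item $\|\Pi\varphi-\mu e_{-k}\overline\varphi\|_W\le\rho^{1-o(1)}$;
\item $|\langle\varphi\varphi^*\rangle|\ge\rho^{o(1)}$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Write $\tau\varphi=\sum_nT_ne_{[n]}$, where $T_n=\gamma_ne^{i\langle n,A(p_*)\rangle}$. Then
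\[
|T_n|=e^{-\langle bn,n\rangle-\langle n,G(p_*)\rangle}.
\]
Let $t_0$ be the largest $b_{jk}$ with $j\ne k$ and $|j|\le|k|$, or zero if there is none. Lemma \ref{rings} gives $t_0=o(\lambda_k)$. For $f_0=\min(G_k,t_0)$, the Cauchy--Schwarz inequality and \eqref{trunc} give
\[
\Big|\sum_jn_jf_0(I_j)\Big|\le\sqrt{t_0\langle bn,n\rangle}=o\big(\langle bn,n\rangle+\lambda_k\big).
\]
By Lemmas \ref{rings} and \ref{near}, $|G_j(p_*)-f_0(I_j)|\le o(\lambda_j)$ for $j\ne k$, while
\[
-o(\lambda_k)\le G_k(p_*)-f_0(I_k)\le\log(1/r)+o(\lambda_k).
\]
Together with Proposition \ref{energy}, this shows that
\begin{equation}\label{Tn}
|T_n|\le\rho^{-o(1)}\,r^{-\max(-n_k,0)}\,e^{-(1-o(1))\|n\|}.
\end{equation}
Split $\varphi=\varphi_0+\varphi_1+\varphi_2$ according to whether $n_k=0$, $n_k=-1$, or neither. Summing \eqref{Tn} and using \eqref{wiener} for $\tau^{-1}$, we get
\begin{equation}\label{parts}
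\begin{aligned}
\|\varphi_0\|_W&\le\rho^{-o(1)},&\|\varphi_0\|_{\rm lg}&\le\rho^{1-o(1)},\\
\|\varphi_1\|_W&\le\rho^{1-o(1)}/r,\qquad&\|\varphi_2\|_W&\le\rho^{1-o(1)}.
\end{aligned}
\end{equation}
This proves (1) for $\varphi$. The terms of $\tau\varphi^*$ have moduli $|T_{-n}|$, so the same proof applies to $\varphi^*$. For $u$, use \eqref{wiener}.

(2) Let $\delta_k$ be the $k$-th unit vector. For $n_k=0$, direct substitution gives
\[
T_{-n-\delta_k}=\mu\,\overline{T_n}\,e^{X_n},\qquad X_n=2\sum_{j\ne k}n_j\big(G_j(p_*)-b_{jk}\big).
\]
By Lemma \ref{near}, $|\mu|=a_ke^{G_k(p_*)}\le\rho^{1-o(1)}/r$, and
\[
|e^{X_n}-1|\le|X_n|e^{|X_n|}\le r\rho^{-o(1)}e^{o(\|n\|)}.
\]
Hence $\|\varphi_1-\mu e_{-k}\overline{\varphi_0}\|_W\le\rho^{1-o(1)}$. The projection $\Pi$ retains only large frequencies, and it removes from $e_{-k}\overline{\varphi_0}$ only large frequencies of $\varphi_0$. So (2) follows from \eqref{parts} and $\rho^2/r^2\le\rho$.

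(3) The sum in Theorem \ref{fay} is an $x$-derivative, so $\langle\varphi\varphi^*\rangle=K(p_*)$. The function $Y\mapsto\int_{\T^g}\log|\theta(Z+iY)|\,dZ$ is even, and it is convex because $\log|\theta|$ is plurisubharmonic. It therefore has its minimum at $Y=0$. It follows that the left side of Fay's identity has modulus at least $1$ at some real $Z$.

For real $Z$, Proposition \ref{energy} gives $|\sum_i2h_i\partial_i\partial_j\log\theta|\le\rho_j^{1-o(1)}$. Since $|A_j'|=|\nabla G_j|$, Lemma \ref{near} bounds the bracket in Fay's identity by $\rho^{-o(1)}$. This proves (3).
\end{proof}

Consider the operator
\[
\mathcal L=\partial_y+E(p_*)-(\partial_x+p_*)^2-u.
\]
Theorem \ref{krich} says that $\mathcal L\varphi=0$. Since $u$ is real, $\overline{\psi^*}$ also solves the adjoint heat equation. Using $\overline{p_*}=p_*-i\xi_k$ and $\eta_k=2H(p_k)$, we find that $\phi=e_k\overline{\varphi^*}$ satisfies
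\[
\mathcal L^{t}\phi=\Delta\phi,\qquad\Delta=2i\big(H(p_*)-H(p_k)\big),
\]
where $\mathcal L^t$ is the transpose. Proposition \ref{divisor} gives $|\Delta|\ge r^4$. As $\Pi$ commutes with derivatives,
\begin{equation}\label{comm}
\Delta\,\langle\phi\,\Pi\varphi\rangle=\langle\phi\,[\mathcal L,\Pi]\varphi\rangle=\langle\phi\,[\Pi,u]\varphi\rangle.
\end{equation}

Expand the right side in the frequencies $m_1,m_2,m_3$ of $\varphi,u,\overline{\varphi^*}$. A term contributes only if $m_1+m_2+m_3=-k$ and exactly one of $|m_3|$ and $|m_2+m_3|$ is at most $|k|/2$. There are three cases.
\begin{itemize}
\item If $m_2$ is not large, then $|m_3|\ge|k|/4$ and $|m_2+m_3|\le3|k|/4$. So both $m_1$ and $m_3$ are large.
\item If $|m_2|>N\ge2|k|$, then $m_2$ and at least one of $m_1,m_3$ are large.
\item If $|k|/4\le|m_2|\le N$, then \eqref{hyp} applies. The sum of these $|\hat u(m_2)|$ is at most $\rho^{2-o(1)}$.
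\end{itemize}
By Lemma \ref{bloch}(1), the right side of \eqref{comm} has modulus at most $\rho^{2-o(1)}/r^2$. Hence $|\langle\phi\,\Pi\varphi\rangle|\le\rho^{2-o(1)}/r^6\le\rho$.

On the other hand, Lemma \ref{bloch}(2) gives
\[
\big|\langle\phi\,\Pi\varphi\rangle-\mu\overline{\langle\varphi\varphi^*\rangle}\big|\le\rho^{1-o(1)}.
\]
By Lemma \ref{bloch}(3), $|\mu|\le\rho^{1-o(1)}$. But Lemma \ref{rings} gives $|\mu|=e^{G_k(p_*)-b_{kk}}\ge l_k/(16r)$. With Proposition \ref{energy}, we conclude that
\[
a_k\le l_k\rho^{-o(1)}\le r\rho^{1-o(1)}<\rho.
\]

\subsection{Modes near the truncation}
Let $N/2<|k|\le N$. This is the only estimate in which constants may depend on $\Lambda$. Call $j\in J$ \emph{low} if $|j|\le N/4$, and \emph{high} otherwise.

\begin{lemma}\label{decouple}
For fixed $i$, we have $\sup_{j\ {\rm high}}b_{ij}\to0$ as $N\to\infty$, uniformly over $M$ and over admissible configurations. For $N$ large, $b_{ij}\le\lambda_i/4$ whenever $i$ is low and $j$ is high.
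\end{lemma}
\begin{proof}
Suppose $\chi(p_i,p_j)\le\chi_0<1$. Then $|p_j-p_i|\le C(\chi_0)h_i$, and admissibility gives $|\xi_j|+|\eta_j|\le C|i|^2$. Since $\Lambda$ is discrete, $|j|\le C(\Lambda,\chi_0)|i|^2$. The first assertion now follows from Lemma \ref{rings}.

Take $\chi_0=1/2$. For $|i|<|j|$, either $b_{ij}\le\log8$, or $|j|\le C(\Lambda)|i|^2$ and $b_{ij}\le\log(4(h_i+h_j)/d_j)$. In both cases
\[
b_{ij}\le C(\Lambda)+(2\sigma+2)\log|i|.
\]
This is at most $\frac s4\log(s|i|)$ for all but finitely many $i$. The first assertion covers the remaining $i$.
\end{proof}

Put $\lambda_*=s\log(MN/4)\ge(1-o(1))\lambda_k$. Split $\tau=\tau_0+\tau_1+\tau_2$ according to whether $\sum_{j\ \rm high}|n_j|$ is $0$, $1$, or larger. Proposition \ref{energy} gives $\|\tau_1\|_W\le e^{-0.9\lambda_*}$ and $\|\tau_2\|_W\le e^{-1.8\lambda_*}$. Hence
\[
\|\log\tau-\log\tau_0-\tau_1/\tau_0\|_W\le\rho_k^{3/2}.
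\]
For low $j$ we have $\lambda_j\ge4\lambda_*|j|/N$, because $\log(Mv)/v$ decreases for $v\ge1$. So $\tau_0-1$ has norm at most $1/2$ in the Wiener algebra with weight $e^{3.6\lambda_*|m|/N}$. It follows that $|\widehat{\log\tau_0}(k)|\le e^{-1.8\lambda_*}\le\rho_k^{3/2}$.

Next, write
\[
\tau_1=\sum_{j\ \rm high}\sum_\pm a_je^{\pm i\zeta_j}e_{\pm j}\,\tau_j^\pm,\qquad
\tau_j^\pm=\sum_ne^{\mp2\sum_in_ib_{ij}}\gamma_ne_{[n]},
\]
where the last sum is over $n$ supported on low indices. Measure $\tau_j^\pm-\tau_0$ in the Wiener algebra with weight $(1+|m|)^{\nu+1}$. By Lemma \ref{decouple}, its $n$-th term is at most $e^{-\|n\|/4}$ and tends to zero as $N\to\infty$. The majorant is largest at $M=s$. By dominated convergence, $\tau_j^\pm/\tau_0-1$ has norm at most $\varepsilon_N$, where $\varepsilon_N\to0$ independently of $j$, $M$ and the configuration. Since $a_j\le4^s\rho_k$ for high $j$,
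\[
\big|\widehat{\tau_1/\tau_0}(k)-a_ke^{i\zeta_k}\big|\le4^s\rho_k\,\varepsilon_N\sum_{m\in\Lambda}(1+|m|)^{-\nu-1}\le\tfrac12\rho_k
\]
for $N\ge N_0(\Lambda,s)$.

Finally, \eqref{hyp} gives $|\widehat{\log\tau}(k)|=|\hat u(k)|/(2\xi_k^2)\le\rho_k^{3/2}$. So $a_k\le\frac12\rho_k+3\rho_k^{3/2}<\rho_k$. This completes the proof of Proposition \ref{apriori}.\qed

\section{Finite-gap potentials with prescribed Fourier coefficients}\label{deg}

\begin{proposition}\label{solve}
Let $s,M,N$ be as in Proposition \ref{apriori}, and let $v_j\in\C$ satisfy $|v_j|\le\rho_j^2$. There is an admissible configuration with $2H(p_j)=\eta_j$ and $\hat u(j)=v_j$ for all $j\in J$.
\end{proposition}
\begin{proof}
We first check continuity in $(z,c)$. The heights are fixed and distinct, so slits never collide. The functions $G_j$ and $H$ vary continuously with slits of positive length. By Lemma \ref{range}, deleting slits of length $O(l)$ changes $H$ and the remaining $G_j$ by $O(l)$. A logarithmic test function shows that $a_j\to0$ as $z_j\to0$. On the admissible set, Proposition \ref{energy} shows that the series \eqref{tau} is dominated and that its terms with $n_j\ne0$ vanish as $z_j\to0$.

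Thus the set $\mathcal O_M$ defined by the strict admissibility inequalities is open, and it is bounded by \eqref{length}. The map
\[
\Phi(z,c)=\big(\widehat{\log\tau}(j),\ 2H(p_j)-\eta_j\big)_{j\in J}\in\C^J\times\R^J
\]
is continuous on its closure. Put $V=(-v_j/(2\xi_j^2))_{j\in J}$.

Suppose that an admissible configuration satisfies $\Phi=(\alpha V,0)$ for some $0\le\alpha\le1$. Proposition \ref{apriori} gives $a_j<\rho_j$, and \eqref{Hb} gives $|4h_jc_j-\eta_j|\le1$. So it does not lie on $\partial\mathcal O_M$, and
\[
\deg(\Phi,\mathcal O_M,(V,0))=\deg(\Phi,\mathcal O_M,0).
\]
Every zero of $\Phi$ in $\mathcal O_M$ has $z=0$. Otherwise we could increase $M$ until $\max_ja_j/\rho_j=1$, contradicting Proposition \ref{apriori}. By excision, the last degree does not change when $M$ is increased.

Take $M$ very large in terms of $N$. Proposition \ref{energy} gives
\[
\widehat{\log\tau}(j)=a_je^{i\zeta_j}+O(M^{-3s/2}),
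\]
whereas $\rho_j\ge(MN)^{-s}$. So at a boundary point with $a_j=\rho_j$, the number $\overline{z_j}\,\widehat{\log\tau}(j)$ has positive real part. At a boundary point with $4h_jc_j-\eta_j=\pm2$, the number $2H(p_j)-\eta_j$ has the same sign, by \eqref{Hb}. The straight-line homotopy from $\Phi$ to the affine map $(z_j,\,4h_jc_j-\eta_j)_{j\in J}$ therefore has no zero on $\partial\mathcal O_M$. The affine map has degree one. Hence $(V,0)$ is attained.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{fin}

\subsection{Periodic approximation of the frequencies}
For an integer $Q\ge1$, take integer parts componentwise and set
\[
\omega_Q=\frac{\lfloor Q\omega\rfloor}Q+\frac{\sqrt2\,\lfloor Q\omega'\rfloor}{Q^2},\qquad\omega_Q'=\frac{\lfloor Q\omega'\rfloor}Q.
\]
These vectors are within $C/Q$ of $\omega$ and $\omega'$. Let $\Lambda_Q$ be the image of $\Z^\nu$ under $m\mapsto(m\cdot\omega_Q,\,m\cdot\omega_Q')$, with the images of the unit vectors as generators. It is discrete, because it lies in the lattice spanned by $(1/Q,0)$ and $(\sqrt2/Q^2,1/Q)$.

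Let $k\in\Lambda_Q\setminus\{0\}$, and choose a preimage $m$ with $|m|=|k|$. If $Q\ge C|m|^{\sigma_0+1}$, then $|\xi_k|\ge\frac12\kappa_0|m|^{-\sigma_0}$. Otherwise, write $Q^2\xi_k=n_1+\sqrt2\,n_2$ with integers $(n_1,n_2)\ne0$ and $|n_2|\le CQ|m|$. Since $|n_1^2-2n_2^2|\ge1$,
\[
|\xi_k|\ge cQ^{-3}|m|^{-1}\ge c'|m|^{-3\sigma_0-4}.
\]
So \eqref{dc} holds with $\sigma=3\sigma_0+4$ and with $\kappa$ independent of $Q$. On any fixed ball in $\Z^\nu$, for $Q$ large, the map to $\Lambda_Q$ is injective and preserves both the norm and the sign of $m\cdot\omega$.

\subsection{Existence and almost periodicity}
Fix $s$ large in terms of $\nu,\kappa,\sigma,L$, and let $L'=2s+\nu+1$. Then $\sum_m|m|^{2s}|\hat U_0(m)|\le C_1\|U_0\|_{C^{L'}}$. We may assume $U_0\ne0$. Put
\[
M=\big(C_1\|U_0\|_{C^{L'}}\big)^{-1/(2s)},
\]
and choose $\varepsilon$ so that $M\ge s$. The periodic function $v_Q=U_0(x\omega_Q+y\omega'_Q)$ then satisfies
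\[
|\hat v_Q(k)|\le\sum_{|m|\ge|k|}|\hat U_0(m)|\le\rho_k^2\qquad(k\ne0).
\]

Apply Proposition \ref{solve} on $\Lambda_Q$, with $N\ge\max(N_0,Q)$ and $v_j=\hat v_Q(j)$. Theorem \ref{krich} gives a global solution $u_Q=2\partial_x^2\log\tau_Q$ of \eqref{kp}, where
\[
\tau_Q=\sum_n\gamma_n^Q\,e^{i\langle n,w^Q\rangle t}\,e_{[n]},\qquad w_j^Q=2\im F(p_j).
\]
The Fourier coefficients of $u_Q(0)$ and $v_Q$ agree for $0<|k|\le N$. Also $\hat v_Q(0)\to0$, because $U_0$ has mean zero. By \eqref{wiener}, $u_Q(0)-v_Q\to0$ uniformly on $\R^2$.

Admissibility and \eqref{dc} give $|p_j|\le e^{o(\lambda_j)}$. Lemma \ref{range} and \eqref{length} then give $|\im(F-p^3)|\le1$, so $|w_j^Q|\le e^{o(\lambda_j)}$. Each derivative of the $n$-th term of $\tau_Q$ therefore costs a factor $e^{o(\|n\|)}$. For large $s$, that term and its derivatives of order at most $L+4$ are bounded by $e^{-3\|n\|/4}$, uniformly in $Q$.

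Let $J_\infty=\{m\in\Z^\nu:m\cdot\omega>0\}$. For fixed $X$ and large $Q$, the terms with $\|n\|\le X$ are indexed by a fixed finite set of finitely supported vectors $n\in\Z^{J_\infty}$. The other terms contribute at most $e^{-X/2}$. Along a diagonal subsequence, $\gamma_n^Q\to\gamma_n$ and $w_j^Q\to w_j$ for all $n$ and $j$. Define
\[
\mathcal T(t,\vartheta)=\sum_n\gamma_n\,e^{i\langle n,w\rangle t+i[n]\cdot\vartheta},\qquad U=2(\omega\cdot\partial_\vartheta)^2\log\mathcal T,
\]
where now $[n]\in\Z^\nu$ and $\vartheta\in\T^\nu$. The same bounds show that this series converges absolutely, together with its derivatives of order at most $L+4$. It is real, and $\gamma_0=1$. Since $\|n\|\ge s\log M$ for $n\ne0$,
\[
\|\mathcal T-1\|_{C^{L+4}(\R\times\T^\nu)}\le CM^{-s/2}.
\]
This proves (1). By absolute convergence, $t\mapsto\mathcal T(t,\cdot)$ is almost periodic in $C^{L+2}(\T^\nu)$. The map $\mathcal T\mapsto U$ is Lipschitz from a neighborhood of $1$ in $C^{L+2}$ to $C^L$, which proves (2).

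Along the subsequence, $u_Q\to U(t,x\omega+y\omega')$ in $C^4_{\rm loc}(\R^3)$. So the limit solves \eqref{kp}--\eqref{data}.

\subsection{Uniqueness}
Let $U$ and $\tilde U$ be two solutions in the stated class. The line $\R\omega$ is dense in $\T^\nu$, so the equation holds on the torus. For $m\ne0$, with $\xi=m\cdot\omega$ and $\eta=m\cdot\omega'$, it reads
\[
4\partial_t\hat U(m)=i\big(3\eta^2/\xi-\xi^3\big)\hat U(m)+3i\xi\,\widehat{U^2}(m).
\]
The linear multiplier is purely imaginary, and $Y=U-\tilde U$ has mean zero. Hence
\[
\frac d{dt}\int_{\T^\nu}Y^2=\frac34\int_{\T^\nu}Y^2\,(\omega\cdot\partial_\vartheta)(U+\tilde U).
\]
Since $Y(0)=0$, Gronwall's inequality gives $Y=0$.\qed

\end{document}
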